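\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathcal G}
\newcommand{\MM}{\mathcal M}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{Nontrivial monodromy of weakly exact Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D12, 53D40, 57R50, 57R65, 55P62}

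\begin{abstract}
We show that the Hamiltonian monodromy of a closed weakly exact Lagrangian can act nontrivially on homology over every ring in which $2\neq0$, can be homotopically nontrivial for a spin Lagrangian, and can be homotopic but not isotopic to the identity. The examples are twists along a Legendrian neck. On the other hand, for a simply connected spin weakly exact Lagrangian of dimension at least five, we prove that only finitely many mapping classes occur.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a closed connected Lagrangian submanifold of a symplectic manifold $(M,\omega)$. Throughout, $M$ is closed or Liouville. The Hamiltonian diffeomorphisms of $M$ that preserve $L$ restrict to a subgroup $\GG\subset\Diff(L)$, the \emph{monodromy group}. We write $\pi_0\GG$ for its image in the mapping class group $\pi_0\Diff(L)$ and, for a ring $R$, $\GG_{*,R}$ for its image in $\Aut(H_*(L;R))$. These groups depend only on the Hamiltonian isotopy class of $L$, and the Lagrangian monodromy problem is to determine them.

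\medskip
They can be nontrivial when $L$ bounds discs of positive area: Yau \cite{Yau} found $\GG_{*,\ZZ}=\ZZ_2$ for the Clifford and Chekanov tori in $\RR^4$. We are concerned with the case where $L$ is \emph{weakly exact}, meaning that $\omega$ vanishes on $\pi_2(M,L)$. Here Hu, Lalonde and Leclercq \cite{HLL} proved that $\GG_{*,\ZZ_2}$ is trivial. They obtained the same conclusion over $\ZZ$ and $\QQ$ under orientation and relative spin assumptions.

\medskip
Later work has added further constraints. Porcelli \cite{Po} showed that $\GG_{*,\ZZ}$ is trivial as soon as $w_2(L)$ vanishes on the tori in $L$ that bound solid tori in $M$. He also showed that every $f\in\GG$ is homotopic to the identity if $L$ is aspherical or a homotopy sphere. Moreover, $f$ is stably homotopic to the identity if $(M,L)$ is \emph{stably polarised}, that is, if there is a real bundle $\mathcal E$ on $M$ and a stable isomorphism $TM\cong\mathcal E\otimes\CC$ taking $TL$ to $\mathcal E|_L$. Restrictions on the isotopy class of $f$ in special situations appear in \cite{DE,CP,PS}. All of this is compatible with $\pi_0\GG$ being always trivial, and to our knowledge no weakly exact example with $\pi_0\GG\ne1$ was known.

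\medskip
Our main result is that triviality fails at each of the three natural levels: homology, homotopy and isotopy.

\begin{theorem}\label{thm:main}
For each of the following statements there are a Weinstein manifold $M$, a closed simply connected (hence exact) Lagrangian $L\subset M$ of dimension $n$, and $f\in\GG$ for which it holds.
\begin{enumerate}
\item[(i)] The dimension $n\geq10$ is arbitrary, and there are $x\in H_3(L;\ZZ)$ and $y\in H^3(L;\ZZ)$ with $\langle y,f^k_*x\rangle=\langle y,x\rangle+2k$ for all $k\geq0$.
\item[(ii)] $n=48$, $L$ is $5$-connected (hence spin), $(M,L)$ is stably polarised, and $f$ acts nontrivially on $\pi_{17}(L)$.
\item[(iii)] The dimension $n\geq11$ is arbitrary, and $f$ is homotopic to the identity but has infinite order in $\pi_0\Diff(L)$.
\end{enumerate}
Apart from the polarisation in {\rm(ii)}, the same statements hold with $M$ a closed K\"ahler manifold in which $L$ is weakly exact.
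\end{theorem}

If $2=0$ in $R$, then $H_*(L;R)=H_*(L;\ZZ_2)\otimes R$. So (i) and \cite{HLL} settle the homological problem for all coefficient rings.

\begin{corollary}
The group $\GG_{*,R}$ is trivial for all closed weakly exact Lagrangians if and only if $2=0$ in $R$.
\end{corollary}

The second theorem describes what survives of the rigidity.

\begin{theorem}\label{thm:finite}
Let $L$ be weakly exact, and suppose that $w_2(L)$ vanishes on the kernel of $\pi_2(L)\to\pi_2(M)$. Then $\GG_{*,R}$ is trivial for every ring $R$. If moreover $L$ is simply connected and $\dim L\geq5$, then $\pi_0\GG$ is finite.
\end{theorem}

The first assertion is a modest refinement of Porcelli's, with spheres in place of tori, and uses his moduli space. The new point is the finiteness. By (i) and (iii), neither conclusion holds without the hypothesis on $w_2$. By (ii), ``finite'' cannot be replaced by ``trivial''.

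\medskip
The idea behind Theorem \ref{thm:main} is as follows. Suppose that $L$ contains a long neck over a Legendrian $\Lambda$. If a loop in $\Diff(\Lambda)$ is contractible among Legendrian embeddings, then twisting the neck by this loop is a monodromy. For the twist to be nontrivial, we need a filling $V$ of $\Lambda$ over which the loop does not extend. We take for $\Lambda$ the conormal of the boundary of a cobordism $W$ in a closed manifold $Q$. We take for $V$ the Lagrangian surgery of the zero section with the graph of $dF$, where $F$ is a function on $W$ with a single critical manifold $Z$. The filling remembers the homotopy class of $Z\to W$, whereas the cobordism remembers only a Whitehead product formed from it. When that product vanishes, $W$ has symmetries that move $Z$, and these give the loop.

The symplectic ingredients are classical: the Lagrangian trace of a slow Legendrian isotopy \cite{EG,Ch}, and Lagrangian surgery \cite{Pol} along a clean intersection (see \cite{MW}). A passage from families of Legendrians to embedded Lagrangians also underlies the recently announced counterexample to the nearby Lagrangian conjecture \cite{OA}, whose results we do not use. Note that our manifolds $M$ are not presented as cotangent bundles. There every monodromy is homotopic to the identity (see \cite{CP}), and we do not decide whether it must be isotopic to it.

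\medskip
The paper is organised as follows. In \S\ref{sec:twist} we construct $L$ and $f$. In \S\ref{sec:proof} we prove Theorem \ref{thm:main} for Weinstein manifolds, assuming a proposition on round handles that is established in \S\ref{sec:round}. We pass to closed manifolds in \S\ref{sec:closed} and prove Theorem \ref{thm:finite} in \S\ref{sec:finite}.

\section{The neck twist}\label{sec:twist}

\subsection{Twisting along a neck}\label{ss:neck}
Let $X$ be a Weinstein domain with contact boundary $(Y,\alpha)$. Let $V\subset X$ be a compact Lagrangian with Legendrian boundary $\Lambda\subset Y$, tangent to the Liouville field near $\Lambda$. Let $V'$ be any compact manifold with boundary $\Lambda$; we call it the \emph{cap}. Glue $([0,K]\times Y,d(e^r\alpha))$ to $X$, and then attach $T^*V'$ along $\{K\}\times\Lambda$, using one Weinstein $k$-handle for each $k$-handle of $V'$ \cite[\S2]{EGL}. The completion is a Weinstein manifold $M\simeq X\cup_\Lambda V'$ containing the closed Lagrangian
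$$L=V\cup([0,K]\times\Lambda)\cup V'.$$
A loop $\phi_{s\in[0,1]}$ in $\Diff(\Lambda)$, equal to the identity for $s$ near $0$ and $1$, defines the \emph{twist} $f\in\Diff(L)$. It is given by $f(r,x)=(r,\phi_{r/K}(x))$ on the neck $[0,K]\times\Lambda$ and is the identity elsewhere.

\begin{lemma}\label{lem:neck}
Suppose that $L$ is simply connected and that the loop $\phi_s$ is contractible in the space of Legendrian embeddings $\Lambda\to Y$. Then $f\in\GG$ for $K$ large.
\end{lemma}

\begin{proof}
Choose Legendrian embeddings $j_{s,t}:\Lambda\to Y$, $(s,t)\in[0,1]^2$, such that $j_{s,1}=\phi_s$ and $j_{s,t}$ is the inclusion when $t=0$ or $s$ is near $0$ or $1$. With $\mathcal R^\tau$ the Reeb flow, put
$$h_t(r,x)=\alpha\big(\partial_rj_{r/K,t}(x)\big),\qquad \Phi_t(r,x)=\big(r,\ \mathcal R^{h_t(r,x)}(j_{r/K,t}(x))\big).$$
Then $\Phi_t^*(e^r\alpha)=e^r(dh_t+h_t\,dr)=d(e^rh_t)$. Since $h_t=O(1/K)$ in the $C^1$-norm, $\Phi_t$ embeds each slice $\{r\}\times\Lambda$ when $K$ is large. So $\Phi_t$ is a Lagrangian embedding. It is the inclusion near both ends of the neck, and therefore extends to a Lagrangian isotopy of $L$. We have $h_0=h_1=0$, so this isotopy runs from the inclusion to $f$. As $H^1(L;\RR)=0$, it is induced by a compactly supported Hamiltonian isotopy.
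\end{proof}

\subsection{A filling from a Morse--Bott function}\label{ss:filling}
Let $Q$ be a closed $n$-manifold and $W\subset Q$ a compact domain with $\partial W=N_-\sqcup N_+$. Call $F:W\to[-1,1]$ \emph{elementary} if $N_\pm=F^{-1}(\pm1)$ are regular levels and the critical set of $F$ is one connected nondegenerate critical manifold $Z\subset F^{-1}(0)$. Let $\nu$ be the normal bundle of $Z$, $D\nu$ a small tubular neighbourhood and $S\nu$ its boundary. Let $\Lambda\subset S^*Q$ be the conormal lift of $\partial W$, cooriented by $dF$. We identify $\Lambda$ with $\partial W$.

\begin{lemma}\label{lem:filling}
In a large disc bundle $X\subset T^*Q$, the Legendrian $\Lambda$ bounds a Lagrangian
$$V\cong(Q\setminus\Int D\nu)\cup_{S\nu}(W\setminus\Int D\nu),$$
where the gluing is by a bundle automorphism of $S\nu$.
\end{lemma}

\begin{proof}
Use $F\mp1$ as a collar coordinate near $N_\pm$. There the graph of $dF$ is the product of the zero section of $T^*N_\pm$ with a half-line in $\{p=1\}\subset T^*\RR$. Bend this half-line inside $\{p\geq1\}$ so that it ends on the vertical ray over $0$. We obtain a Lagrangian copy of $\Int W$ which is the cone over $\Lambda$ at infinity and meets the zero section exactly along $Z$.

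By the Morse--Bott lemma, a neighbourhood of $Z$ in $Q$ is identified with one in $\nu$ so that $F(y)=\frac12\langle Iy,y\rangle$, where $I$ is an orthogonal involution of $\nu$. Choose a metric connection $\nabla$ for which $I$ is parallel. For $y,p$ in the same fibre of $\nu$, let $(y,p)$ denote the covector at $y$ that vanishes horizontally and equals $\langle p,\cdot\rangle$ vertically. On such covectors the Liouville form is $\lambda=\langle p,\nabla y\rangle$, and $dF(y)=(y,Iy)$.

Let $(b_1(\tau),b_2(\tau))$ be an embedded arc in $[0,\epsilon]^2\setminus\{0\}$ from $(\epsilon,0)$ to $(0,\epsilon)$ that follows the axes near its ends. Consider
$$H=\{(b_1(\tau)v+b_2(\tau)Iv,\ b_2(\tau)v):\ v\in\nu,\ |v|=1\}.$$
Since $(y-Ip,p)=(b_1v,b_2v)$, this is an embedded copy of $S\nu\times[0,1]$. On it
$$\lambda=b_2\,db_1+d\big(\tfrac12b_2^2\langle Iv,v\rangle\big)$$
is closed, so $H$ is Lagrangian. Near one end $H$ lies in the zero section, and near the other in the graph of $dF$. Remove from both of these the part over $\{|y|<\epsilon\}$ and insert $H$.
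\end{proof}

\subsection{Round handles}
Let $N$ be a closed simply connected $(n-1)$-manifold and $D\subset N$ a ball around the base point. A cobordism $W$ from $N_-=N$ is \emph{trivial off $D$} if
$$W=\big((N\setminus\Int D)\times[0,1]\big)\cup P,$$
where $P$ is a cobordism relative to the boundary from $D$ to some manifold $P_+$.

Let $Z=Z^\circ\cup D^a$ be a closed connected manifold of dimension $a\geq2$, and let $\kappa:Z\to S^a$ collapse $Z^\circ$. Let $E\to Z$ be a vector bundle of rank $e\geq2$ with a nowhere vanishing section. Write $\Th$ for the Thom space of $E|_{Z^\circ}$ and $\iota\in\pi_e(\Th)$ for the class of a fibre. The following statement is proved in \S\ref{sec:round}.

\begin{prop}\label{prop:round}
Suppose that $n>2(a+e)$, and that $\gamma\in\pi_a(N)$ has vanishing Whitehead product $[\gamma,\iota]\in\pi_{a+e-1}(N\vee\Th)$. Then there is a cobordism $W$ from $N$, with an elementary function $F$, such that:
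\begin{enumerate}
\item[(a)] $W$ is trivial off $D$;
\item[(b)] the critical manifold is $Z$, its negative normal bundle is $E$, and the inclusion $Z\to W$ is homotopic to $\gamma\circ\kappa$;
\item[(c)] $W$ retracts onto $N$, and is built on $N$ with handles of index between $e$ and $a+e$.
\end{enumerate}
\end{prop}

We apply this to
$$N=S^m\times S^{m+1}\times S^c,\qquad c=n-2m-2\geq m+2,$$
where $m$ is $2$ or $6$ and $S^{m+1}$ is the sphere of unit quaternions or octonions. Let $\pr:N\to S^{m+1}$ be the projection. The class $\gamma$ comes from the factor $S^m\times\{1\}\times\{\mathrm{pt}\}$. There are two cases.

\smallskip
\noindent\textbf{Case A.} Here $m=2$ and $n\geq10$. We take $Z=S^1\times S^1$ and $E=\mu\oplus\RR$, with $\mu$ a nontrivial line bundle. The class $\gamma\in\pi_2(S^2)$ has degree $2$.

\smallskip
\noindent\textbf{Case B.} Here $m=6$ and $n=48$. We take $Z=S^{16}$ and $E$ trivial of rank $7$. The class $\gamma\in\pi_{16}(S^6)$ is the suspension of $\gamma'=2(\nu_5\circ\sigma_8)\in\pi_{15}(S^5)$, in Toda's notation.

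\begin{lemma}\label{lem:cases}
In both cases $[\gamma,\iota]=0$, and the suspension $\Sigma\gamma\in\pi_{a+1}(S^{m+1})$ is nonzero.
\end{lemma}

\begin{proof}
Let $i\in\pi_m(N)$ be the class of the first factor. In Case A the bundle $E|_{Z^\circ}$ is not orientable, so $\pi_2(\Th)=H_2(\Th)=\ZZ_2$. Hence $[\gamma,\iota]=[2i,\iota]=[i,2\iota]=0$, while $\Sigma\gamma$ has degree $2$.

For Case B we use \cite[Theorem 7.3]{To}: the elements $\nu_k\circ\sigma_{k+3}\in\pi_{k+10}(S^k)$ have order $8$ for $k=5,6,7$, and the $2$-primary part of $\pi_{22}(S^{12})$ is $\ZZ_2$. Thus $\Sigma\gamma=\Sigma^2\gamma'\neq0$ and $\Sigma^7\gamma'=0$. By naturality of Whitehead products under suspended maps,
$$[\gamma,\iota]=[i\circ\Sigma\gamma',\iota]=\pm[i,\iota]\circ\Sigma^7\gamma'=0.\qedhere$$
\end{proof}

\subsection{Definition of the twist}\label{ss:def}
Fix an open disc $O\subset S^m$ around the base point, and choose the ball $D$ inside $O\times S^{m+1}\times S^c$. Let $W$, $F$ and $P$ be given by Proposition \ref{prop:round}.

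A tubular neighbourhood of $S^m$ in $S^n$ is $\Omega=S^m\times\RR^{m+2}\times\RR^c$, with coordinates $(x,y,w)$. Put $\varrho=((|y|-1)^2+|w|^2)^{1/2}$. The map
$$(x,y,w)\mapsto\big(x,\ y/|y|,\ (|y|-1,w)/\varrho,\ \varrho\big)$$
identifies $\{0<\varrho<1\}$ with $N\times(0,1)$. Let $Q$ be obtained from $S^n$ by replacing the ball $D\times[\frac14,\frac34]$ with the double $P\cup_{P_+}\overline P$. In other words, $N\times[\frac14,\frac34]$ is replaced by $W\cup_{N_+}\overline W$, where the bar denotes a second copy. In particular $W\subset Q$, and Lemma \ref{lem:filling} gives a filling $V$ of $\Lambda=N_-\sqcup N_+$. As caps for the two components we take
$$V'_-=D^{m+1}\times S^{m+1}\times S^c,\qquad V'_+=\overline W\cup_{N_-}V'_-.$$
This defines $L\subset M$ as in \S\ref{ss:neck}.

To define the loop, choose a smooth map $\theta:[0,1]\times S^m\to S^{m+1}$ of degree one such that $\theta_s(x)=1$ when $x\in O$ or $s$ is near $0$ or $1$. Let $\Theta=\Theta_s(x)\in SO(m+2)$ be left multiplication by $\theta_s(x)$. Let $T_t$ be the rotation of $\RR^{m+2}\oplus\RR^{m+2}$ by the angle $\pi t/2$ from the first summand towards the second. Set
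$$G_{s,t}(x)=\diag(\Theta,1)\;T_t\;\diag(\Theta^{-1},1)\;T_t^{-1}.$$
This matrix acts on $y$ and on the first $m+2$ coordinates of $w$. We obtain diffeomorphisms
$$\Psi_{s,t}(x,y,w)=(x,G_{s,t}(x)(y,w))$$
of $\Omega$. They are the identity when $t=0$ or $s$ is near $0$ or $1$. They are also the identity over $O$, so they extend by the identity over $P\cup\overline P$, and give embeddings of a neighbourhood of $W$ in $Q$.

For $t=1$ we have $G_{s,1}=\diag(\Theta,\Theta^{-1})$. Hence $\Psi_{s,1}$ acts on $N\times(0,1)$ through the first factor, and so preserves $W$, $N_-$ and $N_+$. Let $\phi_s$ be its restriction to $\partial W=\Lambda$, and let $f$ be the twist defined by $\phi_s$. On $N_-$ we have
\begin{equation}\label{eq:phi}
\phi_s(x,y,z)=(x,\ \theta_s(x)\,y,\ z')
\end{equation}
for some $z'\in S^c$. The conormal lifts of the embeddings $\Psi_{s,t}|_{\partial W}$ contract the loop $\phi_s$ among Legendrian embeddings. By Lemma \ref{lem:neck} and Lemma \ref{lem:top}(a) below, $f\in\GG$ for $K$ large.

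\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first collect the topology of $L$.

\begin{lemma}\label{lem:top}
In both cases:
\begin{enumerate}
\item[(a)] $L$ is $(m-1)$-connected;
\item[(b)] the map $\gamma:S^a\to N_-$ is null-homotopic in $V$;
\item[(c)] there is a map $\chi:L\to S^{m+1}$ that equals $\pr$ on $[0,K]\times N_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The handles of $W$ have index at least $e\geq m$, and the dual handles have index at least $n-a-e>m$. So $W$ and $N_+$ are $(m-1)$-connected, like $N$. So are the caps. So are the two components of $S^n\setminus(N\times(\frac14,\frac34))$, which have the homotopy types of $S^m\times S^{m+1}$ and of its complement. By the van Kampen and Mayer--Vietoris theorems, $Q$ is $(m-1)$-connected. Removing $Z$ from $Q$ or $W$ preserves this. Finally $S\nu$ is connected, and it is $15$-connected in Case B. The same two theorems give the claim for $V$ and then for $L$.

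(b) In $N_-$ we can push $\gamma$ off $D$. The complement of $D\times[\frac14,\frac34]$ in $S^n$ is a contractible subset of $Q$, so $\gamma$ is null-homotopic in $Q$. By Proposition \ref{prop:round}(b), any section $Z\to S\nu$ is homotopic to $\gamma\circ\kappa$ in $W$, and therefore null-homotopic in $Q$. Since $2a+1<n$, both homotopies can be chosen to avoid $\Int D\nu$. Sections exist, and the gluing map of Lemma \ref{lem:filling} takes sections to sections. So $\gamma\circ\kappa$ is null-homotopic in $V$. In Case B this is the claim. In Case A it shows that $\gamma$ vanishes in $H_2(V)=\pi_2(V)$.

(c) Compose a retraction $W\to N_-$ with $\pr$. The restriction of this map to $Z$ is homotopic to the constant map $\pr\circ\gamma\circ\kappa$. So we may deform it, relative to $\partial W$, to a map $\chi_W$ that is constant on $D\nu$. Define $\chi$ to be $\chi_W$ on $W\setminus\Int D\nu$ and on $\overline W\subset V'_+$, and constant on $Q\setminus\Int D\nu$. On the neck let it be independent of $r$, and on each copy of $V'_-$ let it be the projection to $S^{m+1}$.
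\end{proof}

The sphere $\gamma$ bounds a disc in $V$ by (b), and a disc in $V'_-$ by construction. Joining these discs by the cylinder $[0,K]\times\gamma$ gives a map $\xi:S^{a+1}\to L$. The maps $\chi\circ\xi$ and $\chi\circ f\circ\xi$ agree outside the cylinder. On the cylinder the first is constant, and by \eqref{eq:phi} the second is $(r,z)\mapsto\theta_{r/K}(\gamma(z))$. Since $\theta$ has degree one,
\begin{equation}\label{eq:key}
\chi_*f_*\xi-\chi_*\xi=\pm\Sigma\gamma\quad\text{in }\pi_{a+1}(S^{m+1}).
\end{equation}

\begin{proof}[Proof of {\rm(i)}]
Take Case A. Replacing $f$ by $f^k$ replaces $\theta$ by its pointwise $k$-th power, which has degree $k$. So the degrees of $\chi\circ f^k\circ\xi$ and $\chi\circ\xi$ differ by $\pm2k$, with a sign independent of $k$. Let $x$ be the homology class of $\xi$, and $y$ the pull-back by $\chi$ of the appropriate generator of $H^3(S^3;\ZZ)$.
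\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
Take Case B. By \eqref{eq:key} and Lemma \ref{lem:cases}, $f_*\xi\neq\xi$ in $\pi_{17}(L)$. It remains to construct the polarisation.

The vertical distribution polarises $X\subset T^*Q$, and comparing it with $TV$ gives the stable Gauss map $V\to\mathrm U/\mathrm O$. This map is canonically null-homotopic wherever $V$ is transverse to the fibres. Apart from a collar of $\partial V$, this is the case on both sides of the handle $H$ of Lemma \ref{lem:filling}. Since $N$ and $Z$ are stably parallelisable, $\nu$ is stably trivial by Proposition \ref{prop:round}(b). Its negative part $E$ is trivial, and its positive part has rank $25>16$, so is trivial too. We may therefore take $\nabla$ to be the trivial connection. Then $H=Z\times H_0\subset T^*Z\times T^*\RR^{32}$ with $H_0\cong S^{31}\times[0,1]$. It follows that the Gauss map factors, up to homotopy, through the suspension of $S^{31}$. It is null-homotopic because $\pi_{32}(\mathrm U/\mathrm O)=0$ by Bott periodicity.

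We can thus deform the stabilised polarisation of $X$ so that it is tangent to $V$ along $V$. We extend it over $M\simeq X\cup_\Lambda V'$ by $TV'$.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
Take Case A with $n\geq11$, so that $c\geq5$. Perform surgery on the sphere $B=\{0\}\times S^3\times\{\mathrm{pt}\}$ in the cap $V'_-$ of $N_-$, with the product framing twisted by $\ell\in\pi_3(SO(n-3))=\ZZ$. The new cap is $3$-connected. Let $L_\ell$ be the resulting simply connected Lagrangian and $f_\ell$ its twist, which is a monodromy by Lemma \ref{lem:neck}. We show that a power of $f_\ell$ is homotopic to the identity, and that $f_\ell$ has infinite order in $\pi_0\Diff(L_\ell)$ for some $\ell$. That power then proves (iii).

\smallskip
\emph{A power of $f_\ell$ is homotopic to the identity.} Let $\widehat L_\ell$ be the closed manifold formed by $W$, the neck and the caps. Thus $L_\ell$ is obtained from $\widehat L_\ell$ by replacing $D\nu$ with $Q\setminus\Int D\nu$. Cutting off the isotopy $\Psi_{s,1}$ of $W$ along the neck gives an isotopy of $\widehat L_\ell$ from the identity to $f_\ell^{-1}$. So $f_\ell^{-1}$ is the image of the loop $\Psi_{s,1}|_{D\nu}$ under the isotopy extension homomorphism
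$$\pi_1\Emb(D\nu,\widehat L_\ell)\to\pi_0\Diff(\widehat L_\ell\ \mathrm{rel}\ D\nu)\to\pi_0\Diff(L_\ell).$$
As a loop of maps, $\Psi_{s,1}|_Z$ is freely homotopic to $\phi_s\circ\gamma\circ\kappa$. The latter is a map from the $3$-manifold $S^1\times Z$ to $N_-$, so it is null-homotopic in the $3$-connected cap. By general position, $\Psi_{s,1}|_Z$ is then contractible as a loop of embeddings. By uniqueness of tubular neighbourhoods, $\Psi_{s,1}|_{D\nu}$ is homotopic to a loop of orthogonal automorphisms of $\nu$. Hence $f_\ell$ is isotopic to the twist of a collar $S\nu\times[0,1]$ by a loop of such automorphisms.

The groups $\pi_j\hAut(S^{n-3})$, $j=1,2,3$, are the first three stable stems, which are finite. So the space of fibre homotopy self-equivalences of $S\nu\to Z$ has finite fundamental group. A power of the collar twist is therefore homotopic to the identity.

\smallskip
\emph{The group $H^4(L_\ell;\QQ)$ vanishes.} As $E$ is not orientable, the Thom isomorphism gives $H_*(W,N_-;\QQ)=0$, and duality gives $H_*(W,N_+;\QQ)=0$. So $Q$ has the rational homology of $S^n$. Likewise the union of $W$ and the original caps has the rational homology of the double $S^3\times S^3\times S^c$ of $V'_-$. Neither has rational homology in degree $4$, and $H_3(S\nu)=0$. By Mayer--Vietoris, $H_4(L;\QQ)=0$. The class $[B]\in H_3(L)$ has infinite order, since $\chi|_B$ has degree one. So the surgery creates no rational homology in degree $4$.

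\smallskip
\emph{Infinite order.} Let $Y_\ell$ be the mapping torus of $f_\ell$. If $f_\ell$ has finite order, then $Y_\ell$ is finitely covered by $S^1\times L_\ell$, and so $p_1(Y_\ell)=0$ rationally by the previous step.

Let $L^\circ\subset L$ be the complement of a tubular neighbourhood of $B$, let $B'\subset\partial L^\circ$ be a parallel copy of $B$, and let $Y^\circ$ be the mapping torus of $f|_{L^\circ}$. We may assume that $\xi$ lies in $L^\circ$. The cycle $f\xi-\xi$ is homologous to $(s,z)\mapsto\phi_s(\gamma(z))$, which represents $\pm2[B']$ by \eqref{eq:phi}, because $\pr_*:H_3(N)\to H_3(S^3)$ is an isomorphism. Thus $2[B']=0$ in $H_3(Y^\circ)$, and the complex $Y^\circ\cup_{B'}D^4$ carries a $4$-cycle that runs twice over $D^4$.

For each $\ell$, the inclusion $Y^\circ\to Y_\ell$ extends to this complex, with $D^4$ going to the disc created by the surgery. The pulled-back stable tangent bundles agree on $Y^\circ$. On $D^4$ they differ from the one for $\ell=0$ by the clutching class $\ell\in\pi_3(SO)$, on which $p_1$ takes the value $\pm2\ell$. So the value of $p_1(Y_\ell)$ on our cycle is a constant plus $\pm4\ell$. It is nonzero for all but at most one $\ell$.
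\end{proof}

\section{Localisation of round handles}\label{sec:round}

\begin{proof}[Proof of Proposition \ref{prop:round}]
Put $q=a+e$. Approximate $\gamma\circ\kappa$ by an embedding $Z\subset N$ with $Z^\circ\subset\Int D$. Its normal bundle has rank $n-1-a\geq e+a$, so it splits as $E\oplus E'$. A small sphere bundle $S(E)\subset N$ then has as normal bundle the pull-back of $E^+=E'\oplus\RR$. Let $W$ be obtained by attaching the round handle $D(E)\times_ZD(E^+)$ to $N\times[0,1]$ along $S(E)\times_ZD(E^+)\subset N\times\{1\}$.

The usual function on an elementary cobordism, applied fibrewise, is an elementary function on $W$ with critical manifold $Z$ and negative bundle $E$. The cobordism deformation retracts to $N\cup_{S(E)}D(E)$. This space retracts onto $N$, because $S(E)$ bounds a copy of $D(E)$ in $N$. A nowhere vanishing section of $E$ pushes the critical manifold into $S(E)$, and so gives a homotopy to $\gamma\circ\kappa$. Each $k$-handle of $Z$ contributes an $(e+k)$-handle to $W$. This proves (b) and (c).

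For (a), first attach only the part of the round handle that lies over $Z^\circ$. The result is a cobordism $W^\circ$, with upper boundary $N^\circ_+$, which is trivial off $D$. Let $P^\circ$ be its part over $D$, with upper boundary $P^\circ_+$. The rest of the round handle is a single $q$-handle, attached along a sphere
$$\beta:\partial(D^a\times D^e)\to N^\circ_+.$$
An isotopy of the attaching map does not change $W$ up to diffeomorphism relative to $N$. So it suffices to isotope $\beta$ into $\Int P^\circ_+$.

Collapsing $D$ and shrinking $S(E)$ to $Z$ gives a homotopy equivalence $W^\circ\simeq N\vee\Th$, under which $P^\circ\simeq\Th$. Here $\beta$ becomes a map that sends $S^{a-1}\times D^e$ to $\Th$ and equals $(x,y)\mapsto\gamma(x)$ on $D^a\times S^{e-1}$. Hence
$$\beta=(\gamma\vee\mathrm{id})_*\tilde\beta\quad\text{for some }\tilde\beta\in\pi_{q-1}(S^a\vee\Th),$$
where the projection of $\tilde\beta$ to $S^a$ extends over $D^a\times D^e$ and so is trivial.

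The space $\Th$ is $(e-1)$-connected, and $\iota$ generates $\pi_e(\Th)$. Therefore \cite[Chapter XI, \S1]{Wh}
$$\pi_{q-1}(S^a\vee\Th)=\pi_{q-1}(S^a)\oplus\pi_{q-1}(\Th)\oplus\big(\pi_a(S^a)\otimes\pi_e(\Th)\big),$$
the last summand being included by the Whitehead product. It follows that $\beta=\beta_0+k[\gamma,\iota]$ for some $\beta_0\in\pi_{q-1}(\Th)$ and $k\in\ZZ$. By hypothesis the second term vanishes. So the class of $\beta$ in $\pi_{q-1}(W^\circ)$ comes from $\pi_{q-1}(P^\circ)$.

The handles of $W^\circ$ have index less than $q$, so the dual handles have index greater than $n-q>q$. Thus the inclusions $N^\circ_+\to W^\circ$ and $P^\circ_+\to P^\circ$ induce isomorphisms on $\pi_j$ for $j\leq q-1$. In particular all four spaces are simply connected, and $\beta$ is homotopic in $N^\circ_+$ to a sphere in $\Int P^\circ_+$. Since $\dim N^\circ_+=n-1\geq2(q-1)+2$, that sphere can be taken embedded and the homotopy can be replaced by an isotopy.
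\end{proof}

\section{Closed ambient manifolds}\label{sec:closed}

\begin{lemma}\label{lem:closed}
Every compact subset of a Weinstein manifold $M$ has a neighbourhood that embeds symplectically in a closed K\"ahler manifold $(M',\omega')$ of the same dimension, with $\omega'$ vanishing on $\pi_2(M')$.
\end{lemma}

Apply this to a compact set containing the Lagrangian isotopy of Lemma \ref{lem:neck}. As $L$ is simply connected, $\pi_2(M')\to\pi_2(M',L)$ is onto, so $L$ is weakly exact in $M'$. For the same reason the isotopy is Hamiltonian in $M'$. This gives the last assertion of Theorem \ref{thm:main}.

\begin{proof}[Proof of Lemma \ref{lem:closed}]
A Weinstein manifold is symplectomorphic to a Stein manifold, and the symplectic form of the latter does not depend, up to symplectomorphism, on the choice of a complete exhausting plurisubharmonic function \cite[Chapters 11 and 13]{CE}. So we may assume that $M\subset\CC^d$ is a properly embedded complex submanifold with the induced form. Let $M_\rho=M\cap\{|z|<\rho\}$ contain the given compact set.

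We use Stout's theorem in the form \cite[Theorem 1.8]{DLS}: a relatively compact Runge domain in a Stein manifold is biholomorphic to a Runge domain in the complement of an ample divisor $\mathcal D$ in a projective manifold $S$. Apply it to $M_{\rho+2}$. The coordinates $z_1,\dots,z_d$ can then be approximated on $M_{\rho+1}$ by regular functions on $S\setminus\mathcal D$. For large $k$, these functions and the constant $1$ are sections of the very ample bundle $\mathcal O(k\mathcal D)$. Adjoin small multiples of a basis of sections. We get an embedding $S\subset\PP^{d'}$ whose restriction to $M_{\rho+1}$ is $C^\infty$-close to the inclusion into $\CC^d\times\{0\}\subset\CC^{d'}$.

Let $b:\mathbb T\to\PP^{d'}$ be a finite map from an abelian variety $\mathbb T=\CC^{d'}/\Gamma$. Choose coordinates so that $b(0)=0$ and $db_0$ is the identity. By Sard's theorem there is a projective transformation $\tau$, as close as we like to the dilation $z\mapsto\epsilon z$, such that $b$ is transverse to $\tau(S)$. Then $M'=b^{-1}(\tau(S))$ is a closed complex submanifold of $\mathbb T$. Let $\omega'$ be the restriction of $\epsilon^{-2}$ times the flat form. It vanishes on $\pi_2(M')$ because $\pi_2(\mathbb T)=0$.

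For small $\epsilon$, the local branch $b^{-1}\circ\tau$ embeds $M_{\rho+1}$ in $M'$, and $\epsilon^{-1}b^{-1}\circ\tau$ is $C^\infty$-close to the identity on bounded sets. So the pull-back of $\omega'$ to $M_{\rho+1}$ has a primitive that is $C^\infty$-close to a primitive of $\omega$. Moser's argument gives a symplectic embedding of $M_\rho$.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

Let $n=\dim L$. Let $g_{t\in[0,1]}$ be a Hamiltonian isotopy with $g_1(L)=L$, and put $f=g_1|_L$. We may assume that it is generated by a compactly supported function $H_t$ which vanishes for $t$ near $0$ and $1$. The mapping torus of $f$ is
$$L_f=\{(t,x):x\in g_t(L)\}\subset S^1\times M,\qquad S^1=\RR/\ZZ.$$
The next lemma follows Porcelli \cite{Po}, whose method goes back to Hofer \cite{Ho}. We restrict attention to the homotopy class of constant discs, and we keep track of the discs that fill the boundary loops.

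\begin{lemma}\label{lem:moduli}
Under the hypothesis on $w_2$, there are a closed $n$-manifold $\MM$ and a map $\ev:S^1\times\MM\to L_f$ over $S^1$ such that:
\begin{enumerate}
\item[(a)] for the restriction $\pi:\MM\to L$ of $\ev$ to the fibre over $0$, the virtual bundle $T\MM-\pi^*TL$ is oriented and $\pi$ has degree one;
\item[(b)] the composition $S^1\times\MM\to L_f\to M$ extends to $D^2\times\MM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta_\rho\subset\CC$ be the smooth convex domain obtained by adding two fixed end pieces to the rectangle $[-\rho,\rho]\times[0,1]$. Let the parameters $(\sigma,\rho)$ run first from $(0,1)$ to $(1,1)$, and then increase $\rho$. Fix a compatible almost complex structure $J$, convex at infinity. Consider the maps $u:\Delta_\rho\to M$ such that
$$\tilde u(z)=g^{-1}_{\sigma\operatorname{Im}z}(u(z))$$
has boundary on $L$ and is null-homotopic relative to $L$. By Stokes' theorem, $|\int u^*\omega|\leq2\max|H_t|$.

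Impose the equation $\bar\partial_Ju=\mathfrak p$. Here $\mathfrak p$ is a generic, uniformly small inhomogeneous term, supported in the interior of the end pieces and in a fixed compact subset of $M$, and zero for $\sigma=0$. The solutions have uniformly bounded energy and stay in a compact set. Weak exactness rules out sphere and disc bubbles. For $\sigma=0$ the solutions are the constant maps to $L$, which are regular. Stopping at a generic $\rho$, we obtain a compact cobordism $\mathcal W$ from $L$ to a closed manifold $\MM$. The evaluation $\pi(u)=u(0)$ maps $\mathcal W$ to $L$ and is the identity on the first boundary component.

The space of null-homotopic discs $\tilde u$ fibres over $L$ by evaluation, with a section given by the constant discs. The fibre is connected, with fundamental group $\pi_3(M,L)$. Consider the determinant line of the linearised operator, tensored with $\pi^*\det TL$. It is trivial along the section. On the loop in the fibre given by $\beta\in\pi_3(M,L)$, its first Stiefel--Whitney class equals $\langle w_2(L),\partial\beta\rangle$ by \cite[Theorem 1.1]{Ge}, and this vanishes by hypothesis. So $T\mathcal W-\pi^*TL$ is orientable, and (a) follows.

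If $\rho$ is large, the path $u([0,i])$ is as short as we wish for every $u\in\MM$. Otherwise, letting $\rho\to\infty$, we would obtain a nonconstant $J$-holomorphic strip of finite energy with boundary on $L$. By removal of singularities this would be a disc of positive area, which is impossible.

The left half of $\partial\Delta_\rho$ gives a path $z\mapsto(\operatorname{Im}z,u(z))$ in $L_f$. Close it up with the nearest-point projection of $u([0,i])$ to $L$. The resulting loop depends continuously on $u$. Its projection to $S^1$ has degree one and does not depend on $u$. In $M$ it bounds the left half of $u$, together with the short geodesics of the projection. A homotopy makes these loops into sections of $L_f\to S^1$, and this defines $\ev$.
\end{proof}

The existence of $\ev$ means that $f\circ\pi\simeq\pi$. By (a), $\pi_*:H_*(\MM;R)\to H_*(L;R)$ is surjective, the Gysin map being a right inverse. Hence $f_*$ is the identity, which is the first assertion of the theorem.

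\medskip
From now on $L$ is simply connected. The next proof inverts a map of nonzero degree at the level of modules, a device used for a different purpose in \cite{MSZ}.

\begin{lemma}\label{lem:rational}
The fibrewise rationalisation of $L_f\to S^1$ has a fibre homotopy trivialisation, equal to the identity on the fibre over $0$, under which $p_i(L_f)=1\times p_i(L)$ for all $i$.
\end{lemma}

\begin{proof}
Let $(A,d)$ be the minimal Sullivan model of $L$, and $C$ the algebra of rational polynomial forms on $\MM$. Since $f$ acts trivially on homology, $L_f$ is nilpotent and has a model $\Lambda(t)\otimes A$ over $\Lambda(t)$, with $|t|=1$ \cite[Theorem 20.3]{Ha}. Its differential is $D(a)=da+t\,\vartheta(a)$, where $\vartheta$ is a closed derivation of degree $0$. The map $\ev$ is modelled by a $\Lambda(t)$-algebra map
$$\ev^*:\Lambda(t)\otimes A\to\Lambda(t)\otimes C,\qquad \ev^*(a)=\pi^*a+t\,\eta(a).$$
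Here $\eta\in\Der(A,C)$ has degree $-1$, and compatibility with the differentials reads $\pi^*\vartheta=-(d\eta+\eta d)$.

Let $A^\vee$ be the dual of $A$, shifted by $n$. The formula $r(b)(a)=\int_\MM b\cdot\pi^*a$ defines a map of dg $A$-modules $r:C\to A^\vee$. By Lemma \ref{lem:moduli}(a) and Poincar\'e duality, $r\pi^*$ is a quasi-isomorphism. As $A$ is a Sullivan algebra, the induced map $\Der(A,A)\to\Der(A,A^\vee)$ is a quasi-isomorphism too. It sends $\vartheta$ to the coboundary of $-r\eta$. So there is $\zeta\in\Der(A,A)$ of degree $-1$ such that
$$\vartheta=-(d\zeta+\zeta d)\qquad\text{and}\qquad r\eta-r\pi^*\zeta\ \text{ is a coboundary.}$$
The first property says that $\psi(a)=a+t\,\zeta(a)$ defines an isomorphism from $(\Lambda(t)\otimes A,D)$ to $(\Lambda(t)\otimes A,d)$. Its realisation is our trivialisation.

Let the $D$-cocycle $a+tb$ represent $p_i(L_f)$, so that $a$ represents $p_i(L)$. The complexified vertical tangent bundle of $L_f$ is the pull-back of $TM$. So $p_i(L_f)$ comes from $M$, and by Lemma \ref{lem:moduli}(b) the $t$-component $\eta(a)+\pi^*b$ of $\ev^*(a+tb)$ is exact. Apply $r$. Since $da=0$, the second property of $\zeta$ shows that $r\pi^*(\zeta(a)+b)$ is exact. Hence the cocycle $\zeta(a)+b$ is exact, and $\psi(a+tb)=a+t(\zeta(a)+b)$ is cohomologous to $a$.
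\end{proof}

For $n\geq5$, only finitely many mapping classes satisfy the conclusion of Lemma \ref{lem:rational}. This is a form of Sullivan's theorem \cite[Theorem 13.3]{Su}, and we recall the argument. The map $\pi_0\hAut(L)\to\pi_0\hAut(L_\QQ)$ has finite kernel \cite[\S10]{Su}. So the classes homotopic to the identity have finite index in $\pi_0\GG$, and it suffices to count those.

By Cerf's pseudoisotopy theorem, the mapping classes homotopic to the identity form the quotient of the smooth structure group $\mathcal S$ of $L\times[0,1]$, relative to the boundary, by the image of $\pi_1\hAut(L)$. An element of $\mathcal S$ is represented by a diffeomorphism together with a homotopy to the identity. The $S^1$-components of the Pontryagin classes of its mapping torus define a homomorphism
$$\delta:\mathcal S\to\bigoplus_iH^{4i-1}(L;\QQ).$$
By the surgery exact sequence, $\delta$ has finite kernel and finitely generated image.

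For $f\in\GG$ homotopic to the identity, the chosen homotopy and the rational one of Lemma \ref{lem:rational} differ by an element of $\pi_1\hAut(L_\QQ)=\pi_1\hAut(L)\otimes\QQ$. Thus $\delta(f)$ is a torsion element of the finitely generated abelian group $\delta(\mathcal S)/\delta(\pi_1\hAut(L))$. This leaves finitely many possibilities for $f$, and Theorem \ref{thm:finite} is proved. \qed

\begin{thebibliography}{99}

\bibitem{Ch} B. Chantraine, \emph{Lagrangian concordance of Legendrian knots}, Algebr. Geom. Topol. 10 (2010), 63--85.

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloq. Publ. 59, 2012.

\bibitem{CP} S. Courte and N. Porcelli, \emph{On the parametrised Whitehead torsion of families of nearby Lagrangian submanifolds}, arXiv:2506.06110.

\bibitem{DLS} J.-P. Demailly, L. Lempert and B. Shiffman, \emph{Algebraic approximations of holomorphic maps from Stein domains to projective manifolds}, Duke Math. J. 76 (1994), 333--363.

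\bibitem{DE} G. Dimitroglou Rizell and J. D. Evans, \emph{Exotic spheres and the topology of symplectomorphism groups}, J. Topol. 8 (2015), 586--602.

\bibitem{EGL} Y. Eliashberg, S. Ganatra and O. Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020), arXiv:1510.01287.

\bibitem{EG} Y. Eliashberg and M. Gromov, \emph{Lagrangian intersection theory: finite-dimensional approach}, Amer. Math. Soc. Transl. Ser. 2, 186 (1998), 27--118.

\bibitem{Ge} P. Georgieva, \emph{The orientability problem in open Gromov--Witten theory}, Geom. Topol. 17 (2013), 2485--2512.

\bibitem{Ha} S. Halperin, \emph{Lectures on minimal models}, M\'em. Soc. Math. France 9--10 (1983).

\bibitem{Ho} H. Hofer, \emph{Lusternik--Schnirelman-theory for Lagrangian intersections}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988), 465--499.

\bibitem{HLL} S. Hu, F. Lalonde and R. Leclercq, \emph{Homological Lagrangian monodromy}, Geom. Topol. 15 (2011), 1617--1650.

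\bibitem{MW} C. Y. Mak and W. Wu, \emph{Dehn twist exact sequences through Lagrangian cobordism}, Compos. Math. 154 (2018), 2485--2533.

\bibitem{MSZ} A. Milivojevi\'c, J. Stelzig and L. Zoller, \emph{Formality is preserved under domination}, preprint, 2023.

\bibitem{OA} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{Pol} L. Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. 1 (1991), 198--210.

\bibitem{Po} N. Porcelli, \emph{Families of relatively exact Lagrangians, free loop spaces and generalised homology}, Selecta Math. 30 (2024), arXiv:2202.09677.

\bibitem{PS} N. Porcelli and I. Smith, \emph{Bordism from quasi-isomorphism}, arXiv:2509.21587.

\bibitem{Su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977), 269--331.

\bibitem{To} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Stud. 49, 1962.

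\bibitem{Wh} G. W. Whitehead, \emph{Elements of homotopy theory}, Grad. Texts in Math. 61, 1978.

\bibitem{Yau} M.-L. Yau, \emph{Monodromy and isotopy of monotone Lagrangian tori}, Math. Res. Lett. 16 (2009), 531--541.

\end{thebibliography}

\end{document}
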